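\documentclass[11pt]{article}

\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}
\usepackage{lmodern}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage{microtype}
\usepackage{enumitem}
\usepackage[hidelinks]{hyperref}

\allowdisplaybreaks

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\E}{\mathbb{E}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\norm}[1]{\left\lVert #1\right\rVert}
\newcommand{\abs}[1]{\left\lvert #1\right\rvert}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Maj}{Maj}

\title{\textbf{A Near-Optimal Form of Bourgain's Booster Theorem\\
on Arbitrary Product Spaces}\\[0.35em]
\large A weighted bootstrap without hypercontractivity}
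\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $f$ be a Boolean function on a product of arbitrary probability spaces,
and let $K$ be its total influence divided by its variance. For variance
bounded below, Bourgain's sharp threshold theorem gives $O(K)$ coordinates of
a random input that shift the mean of $f$ by $\exp(-O(K^2))$, with
probability $\exp(-O(K^2))$. We prove that the shift can be taken to be
$\exp(-O(K\log 2K))$ and the probability to be $\exp(-O(K))\Var f$, with no
assumption on the spaces or the variance, and without monotonicity. The
exponent in the probability has the optimal order. The exponent in the shift
is optimal up to the logarithm, whose removal would prove the Fourier
min-entropy--influence conjecture for balanced functions. The proof rests on
the inequality
\[
 \sum_{S\ne\emptyset}|S|^{-25}\,\E\abs{f_S}^{\,2-\frac{2}{5|S|-1}}
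 \le3\sum_i\E\abs{f-\E_if}
\]
for the Efron--Stein components of a function with values in $[0,1]$.
\end{abstract}

\tableofcontents

\section{Introduction}

On the uniform cube, a Boolean function of small total influence is governed
by a few variables. This is the content of the theorems of Kahn, Kalai and
Linial \cite{KKL} and of Friedgut \cite{Friedgut98}. Both use
hypercontractivity, and both fail for strongly biased measures, which are the
measures that arise in threshold problems.

Bourgain found a substitute in his appendix to Friedgut's paper
\cite{Friedgut99}. A function of total influence $K$ and constant variance
has \emph{boosters}: partial assignments to $O(K)$ coordinates that move its
mean by $\exp(-O(K^2))$. He treated monotone functions on the biased cube.
The version for all Boolean functions on all product spaces is in
\cite[Section 10.5]{ODonnell}.

The theorem has been developed in several directions. Hatami \cite{Hatami}
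proved an approximation by pseudo-juntas, and Liu and Meng \cite{LiuMeng}
recently proved Friedgut's conjecture on the approximation of increasing
functions by narrow DNFs. Hopkins \cite{Hopkins} carried the booster theorem
over to high-dimensional expanders, again with the bound $\exp(-O(K^2))$.

Examples only force the exponent to be at least linear in $K$. We know of two
cases in which the gap between $K$ and $K^2$ has been closed or narrowed.

Keevash, Lifshitz, Long and Minzer \cite{KLLM} showed that a \emph{monotone}
function on the biased cube has a booster of strength $\exp(-O(K))$. Their
statement gives one booster and does not say that a random input is likely to
contain it. For general functions they obtain a large generalized influence,
which need not give a booster. In a parity, for instance, each coordinate has
full influence and no proper set of coordinates moves the mean.

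On the \emph{uniform} cube, Kelman, Kindler, Lifshitz, Minzer and Safra
\cite{KKLMS}, building on Bourgain and Kalai \cite{BourgainKalai}, found
Fourier coefficients of size $\exp(-O(K\log 2K))$, and hence boosters of that
strength. Their argument uses hypercontractivity of the cube.

In the full generality of Bourgain's theorem the best exponent known to us
is still $K^2$. Here we show that the true exponent is $K^{1+o(1)}$.

\subsection{The problem and the result}

Let $\Omega=\Omega_1\times\dots\times\Omega_n$ be a product of probability
spaces. Write $\E_i$ for integration in the $i$th coordinate. For a
measurable $f:\Omega\to\{0,1\}$ of positive variance put
\[
 I(f)=\sum_{i=1}^n\norm{f-\E_if}_2^2,
 \qquad
 K=\frac{I(f)}{\Var f}\ge1 .
\]
For $x\in\Omega$ and $T\subseteq[n]$, the \emph{boost} of $T$ at $x$ is
\[
 b_T(x)=\bigl|\E[f\mid x_T]-\E f\bigr| .
\]
The problem is to decide how large a boost can be guaranteed with
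$|T|=O(K)$, and for how many $x$.

\begin{theorem}[Booster theorem]
\label{thm:main}
For every product probability space and every $f:\Omega\to\{0,1\}$ of
positive variance,
\[
 \Pr_x\Bigl\{\text{there is $T$ with }|T|\le4K\text{ and }
 b_T(x)\ge(4K)^{-300K}\Bigr\}
 \ \ge\ \frac18\,3^{-8K}\Var f .
\]
\end{theorem}

Even for balanced functions, neither bound can be raised to $\exp(-o(K))$;
see Section~\ref{sec:limits}. We do not remove the factor $\log K$ in the
exponent of the boost. On the uniform cube that would prove the balanced case
of the min-entropy form of the Friedgut--Kalai conjecture \cite{FriedgutKalai}.

Theorem~\ref{thm:main} comes from an inequality for the Efron--Stein
components $f_S$, whose definition is recalled in Section~\ref{sec:notation}.

\begin{theorem}[Weighted moment inequality]
\label{thm:moment}
For every product probability space and every measurable $f:\Omega\to[0,1]$,
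\begin{equation}
\label{eq:moment}
 \sum_{S\ne\emptyset}|S|^{-25}\,\E\abs{f_S}^{\,2-\frac2{5|S|-1}}
 \le3\sum_{i=1}^n\norm{f-\E_if}_1 .
\end{equation}
\end{theorem}

The exponents in \eqref{eq:moment} are smaller than $2$, so the inequality
limits the $L^2$ mass that can sit on small values of the components.
Section~\ref{sec:boosters} draws three more conclusions from it:
\begin{itemize}
\item a bound for boosters of any prescribed size $r$, which for fixed $r$
is polynomial in $K$ and has degree of the optimal order in $r$;
\item a pointwise sparsity theorem with $\exp(O(k\log k))$ components, where
Bourgain's argument gives $\exp(O(k^2))$;
\item the extension of the entropy bound of \cite{KKLMS} to every product
space.
\end{itemize}

\subsection{Sources of the ingredients}

Every estimate used in the proof of Theorem~\ref{thm:moment} is proved below.
Several of the ideas are borrowed, as follows.

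\paragraph{The weighted bootstrap.}
We sum over all levels with a polynomial weight, bound rows and columns by
restrictions of the same function, and gain a contraction from balanced
splittings. This scheme is due to Pellegrino and Teixeira \cite{PT}, who used
it for Bohnenblust--Hille constants. The grading by the number of active
coordinates, the coloring of whole coordinates and the cutoff in the number
of variables are as in Slote and Volberg \cite{SV}. Ivanisvili
\cite{Ivanisvili} closes the scheme by bounding a geometric mean by a sum,
and so do we.

\paragraph{Influences under restriction.}
Reducing the degree by random partitions, with the total influence as the
quantity that is passed to restrictions, goes back to
\cite{BourgainKalai,KKLMS}.

\paragraph{Square functions.}
Square function estimates for the Efron--Stein decomposition are due to
Bourgain \cite{BourgainWalsh}; see also \cite[Section 10.4]{ODonnell}.
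Lemmas~\ref{lem:low} and \ref{lem:four} are explicit versions of them. The
constant $q-1$ in Lemma~\ref{lem:low} is the one familiar from Burkholder's
martingale inequalities \cite{Burkholder}. The last step, from large
components to boosters, is also Bourgain's.

\paragraph{What is added here.}
The arguments in \cite{PT,SV,Ivanisvili,KKLMS} work with scalar coefficients
and hypercontractivity. We work with the random array $(f_S(x))_S$ and a
square function estimate whose constant tends to $1$ as $q\to2$. The usual
two-factor inequality of Blei \cite{Blei} does not integrate in $x$ with the
right exponents. We replace it by the three-factor inequality of
Lemma~\ref{lem:three}, whose extra factor is controlled by the boundedness of
$f$.

\subsection{Delicate points of the argument}

\begin{enumerate}
\item \textbf{Small atoms.}
No step compares two different $L^q$ norms of a low-degree function. This is
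why the constants do not depend on the spaces $\Omega_i$.

\item \textbf{Correlated rows and columns.}
Row sums and column sums are functions of the same point $x$, and both may be
large on the same rare event. The third factor in Lemma~\ref{lem:three} pays
for this. It has size at most $9^r\Var f$ at level $r$, and it is raised to
the power $1/(5r-1)$.

\item \textbf{The bottom level.}
The square function estimate is useless at $q=1$. Our exponents start at
$3/2$, so blocks with one coordinate need no separate treatment.

\item \textbf{Many bidegrees at once.}
A separate estimate for each bidegree would lose a factor proportional to the
level. Lemma~\ref{lem:rows} handles all the relevant bidegrees with one
absolute constant.

\item \textbf{A priori finiteness.}
We absorb a constant $\Gamma_n$ into the left side of an inequality. It is
first shown to be finite, by a crude bound that depends on $n$.
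\end{enumerate}

\section{Efron--Stein notation and the exponents}
\label{sec:notation}

All functions are bounded and measurable, and logarithms are natural. Put
$L_i=\mathrm{Id}-\E_i$. The Efron--Stein components of $f$ are
\begin{equation}
\label{eq:ES}
 f_S=\prod_{i\in S}L_i\prod_{i\notin S}\E_i\,f
 =\sum_{T\subseteq S}(-1)^{|S\setminus T|}\,\E[f\mid x_T] .
\end{equation}
They are pairwise orthogonal and sum to $f$. Hence
\[
 \Var f=\sum_{S\ne\emptyset}\norm{f_S}_2^2,
 \qquad
 I(f)=\sum_i\norm{L_if}_2^2=\sum_S|S|\,\norm{f_S}_2^2 .
\]
In particular, for every $k>0$,
\begin{equation}
\label{eq:tail}
 \sum_{|S|>k}\norm{f_S}_2^2\le\frac{I(f)}k .
\end{equation}

We also use the $L^1$ influence
\[
 J(f)=\sum_i\norm{L_if}_1 .
\]
If $f$ takes values in $[0,1]$, then $\abs{L_if}\le1$, and so
\begin{equation}
\label{eq:VIJ}
 \Var f\le I(f)\le J(f).
\end{equation}
If $f$ is Boolean, then $J(f)=2I(f)$, because a Bernoulli variable of mean $t$
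has variance $t(1-t)$ and mean absolute deviation $2t(1-t)$.

For $r\ge1$ set
\begin{equation}
\label{eq:exponents}
 \kappa_r=5r-1,
 \qquad
 q_r=2-\frac2{\kappa_r},
 \qquad
 M_r(f)=\sum_{|S|=r}\E\abs{f_S}^{q_r}.
\end{equation}
Thus $3/2\le q_r<2$. The numbers $\kappa_r$ are chosen so that
\begin{equation}
\label{eq:additive}
 \kappa_u+\kappa_v+1=\kappa_{u+v}.
\end{equation}

\section{Analytic inputs}

\subsection{Tensorization}

In this section $\abs{\cdot}$ also denotes the Euclidean norm.

\begin{lemma}[Reduction to two vectors]
\label{lem:tensor}
Let $q>1$ and $0\le\rho\le1$. Suppose that
\begin{equation}
\label{eq:two-vectors}
 (1+\rho^2t^2)^{q/2}+qc\le(1+2c+t^2)^{q/2}
 \qquad\text{whenever }\abs c\le t .
\end{equation}
Then, on every product probability space and for every $h:\Omega\to\R$,
\[
 \E\Bigl(\sum_S\rho^{2|S|}h_S^2\Bigr)^{q/2}\le\E\abs h^q .
\]
\end{lemma}

\begin{proof}
Let $m,d\in\R^D$ with $m\ne0$. Taking $t=\abs d/\abs m$ and
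$c=\langle m,d\rangle/\abs m^2$ in \eqref{eq:two-vectors} gives
\begin{equation}
\label{eq:vector}
 (\abs m^2+\rho^2\abs d^2)^{q/2}+q\abs m^{q-2}\langle m,d\rangle
 \le\abs{m+d}^q .
\end{equation}
For $g:\Omega\to\R^D$ define $V_ig:\Omega\to\R^{2D}$ by
$V_ig=(\E_ig,\rho L_ig)$. Fix all coordinates except the $i$th, and put
$m=\E_ig$ and $d=L_ig$. If $m\ne0$, integrate \eqref{eq:vector} in $x_i$. The
linear term vanishes, so $\E_i\abs{V_ig}^q\le\E_i\abs g^q$. If $m=0$, the same
bound holds because $\rho\le1$. Therefore $\E\abs{V_ig}^q\le\E\abs g^q$.

Apply $V_1,\dots,V_n$ in turn to $h$. The entries of the resulting vector are
the functions $\rho^{|S|}h_S$, $S\subseteq[n]$.
\end{proof}

\subsection{The square function below exponent two}

\begin{lemma}
\label{lem:low}
For $1<q\le2$ and every $h:\Omega\to\R$,
\[
 \E\Bigl(\sum_S(q-1)^{2|S|}h_S^2\Bigr)^{q/2}\le\E\abs h^q .
\]
\end{lemma}

\begin{proof}
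We verify \eqref{eq:two-vectors} with $\rho=q-1$. The function
$c\mapsto(1+2c+t^2)^{q/2}-qc$ is concave on $[-t,t]$. Its minimum is
therefore one of the endpoint values $(1+t)^q-qt$ and $\abs{1-t}^q+qt$.

The first value is the smaller. Indeed, $(1+t)^q-\abs{1-t}^q$ vanishes at
$t=0$, and its derivative is at most $2q$. For $t\le1$ this follows from
$(1+t)^\rho+(1-t)^\rho\le2$. For $t\ge1$ it follows from
$(1+t)^\rho-(t-1)^\rho\le2^\rho$.

It remains to show that $(1+\rho^2t^2)^{q/2}\le(1+t)^q-qt$ for $t\ge0$. There
is equality at $t=0$, so it suffices to compare derivatives:
\[
 \rho^2t\,(1+\rho^2t^2)^{(\rho-1)/2}\le(1+t)^\rho-1 .
\]
By concavity the right side is at least $\rho t(1+t)^{\rho-1}$. Hence it is
enough that
\[
 \rho\left(\frac{1+t}{\sqrt{1+\rho^2t^2}}\right)^{1-\rho}\le1 .
\]
By Cauchy--Schwarz the fraction is at most $\sqrt{1+\rho^2}/\rho$. The left
side is thus at most $\rho^\rho(1+\rho^2)^{(1-\rho)/2}$, whose logarithm is at
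most
\[
 -\rho(1-\rho)+\tfrac12\rho^2(1-\rho)\le0 . \qedhere
\]
\end{proof}

\subsection{The square function at exponent four}

\begin{lemma}
\label{lem:four}
For every $f:\Omega\to[0,1]$ and every real $k\ge1$,
\[
 \E\Bigl(\sum_{1\le|S|\le k}f_S^2\Bigr)^2\le9^k\Var f .
\]
\end{lemma}

\begin{proof}
Take $q=4$ and $\rho^2=1/3$. After expansion, \eqref{eq:two-vectors} reads
\[
 \frac{t^4}9\le\frac43t^2+(2c+t^2)^2 .
\]
For $t\le3$ the first term on the right suffices. For $t\ge3$ we have
$2c+t^2\ge t^2-2t\ge t^2/3$, and the second term suffices.
Lemma~\ref{lem:tensor}, applied to $h=f-\E f$, now gives
\[
 \E\Bigl(\sum_{S\ne\emptyset}3^{-|S|}f_S^2\Bigr)^2\le\E h^4\le\E h^2=\Var f ,
\]
where we used $\abs h\le1$. Keep only the terms with $|S|\le k$.
\end{proof}

\section{A mixed-norm tool}

The following inequality involves no product structure.

\begin{lemma}[Three-factor inequality]
\label{lem:three}
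Let $(a_{\alpha\beta})$ be a finite array of bounded nonnegative random
variables, and put
\[
 R_\alpha=\sum_\beta a_{\alpha\beta}^2,
 \qquad
 C_\beta=\sum_\alpha a_{\alpha\beta}^2,
 \qquad
 W=\sum_{\alpha,\beta}a_{\alpha\beta}^2 .
\]
If $u,v\ge1$ and $r=u+v$, then
\[
 \E\sum_{\alpha,\beta}a_{\alpha\beta}^{q_r}
 \le
 \Bigl(\E\sum_\alpha R_\alpha^{q_u/2}\Bigr)^{\kappa_u/\kappa_r}
 \Bigl(\E\sum_\beta C_\beta^{q_v/2}\Bigr)^{\kappa_v/\kappa_r}
 \bigl(\E W^2\bigr)^{1/\kappa_r}.
\]
\end{lemma}

\begin{proof}
By \eqref{eq:additive}, $q_r=2(\kappa_u+\kappa_v)/\kappa_r$. Wherever
$a_{\alpha\beta}>0$ we therefore have the identity
\[
 a_{\alpha\beta}^{q_r}
 =\bigl(a_{\alpha\beta}^2R_\alpha^{-1/\kappa_u}\bigr)^{\kappa_u/\kappa_r}
  \bigl(a_{\alpha\beta}^2C_\beta^{-1/\kappa_v}\bigr)^{\kappa_v/\kappa_r}
  \bigl(R_\alpha C_\beta\bigr)^{1/\kappa_r}.
\]
The three outer exponents sum to $1$. Apply H\"older's inequality to the
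expectation and the sum over $\alpha,\beta$ together, restricted to the set
where $a_{\alpha\beta}>0$. Summing the first bracket over $\beta$ gives
$R_\alpha^{1-1/\kappa_u}=R_\alpha^{q_u/2}$. The second bracket is treated in
the same way. Finally, $\sum_{\alpha,\beta}R_\alpha C_\beta=W^2$.
\end{proof}

\section{The weighted sum and its rows and columns}

The left side of \eqref{eq:moment} is
\[
 \G(f)=\sum_{r\ge1}\frac{M_r(f)}{r^{25}} .
\]
Let $\Gamma_n$ be the least constant such that
\begin{equation}
\label{eq:Gamma}
 \G(f)\le\Gamma_nJ(f)
\end{equation}
for every product of at most $n$ probability spaces and every $f$ on it with
values in $[0,1]$.

This constant is finite. If $i\in S$, then \eqref{eq:ES} gives
$\norm{f_S}_1\le2^{|S|-1}\norm{L_if}_1$ and $\norm{f_S}_\infty\le2^{|S|-1}$.
Hence $\E\abs{f_S}^{q}\le4^{|S|-1}J(f)$ for $1\le q\le2$, and
$\Gamma_n\le8^n$.

Fix $f:\Omega\to[0,1]$ and $A\subseteq[n]$. Write $x=(y,z)$, where $y$
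consists of the coordinates in $A$ and $z$ of the others. From now on
$\alpha\subseteq A$ and $\beta\subseteq[n]\setminus A$. For $u,v\ge1$ define
\begin{align*}
 M^A_{u,v}&=\sum_{|\alpha|=u}\ \sum_{|\beta|=v}
   \E\abs{f_{\alpha\cup\beta}}^{q_{u+v}},\\
 X_{u,v}&=\sum_{|\alpha|=u}
   \E\Bigl(\sum_{|\beta|=v}f_{\alpha\cup\beta}^2\Bigr)^{q_u/2},
 \qquad
 Y_{u,v}=\sum_{|\beta|=v}
   \E\Bigl(\sum_{|\alpha|=u}f_{\alpha\cup\beta}^2\Bigr)^{q_v/2}.
\end{align*}

\begin{lemma}[Rows and columns]
\label{lem:rows}
For all $u,v\ge1$,
\[
 \sum_{w=1}^{3u}X_{u,w}\le128\,\E_zM_u\bigl(f(\cdot,z)\bigr),
 \qquad
 \sum_{w=1}^{3v}Y_{w,v}\le128\,\E_yM_v\bigl(f(y,\cdot)\bigr).
\]
\end{lemma}

\begin{proof}
We prove the first bound; the second is symmetric. Put $q=q_u$ and
$\rho=q-1=1-2/\kappa_u$. Bernoulli's inequality gives
\begin{equation}
\label{eq:rho}
 \rho^u\ge1-\frac{2u}{5u-1}\ge\frac12 .
\end{equation}
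Fix $\alpha$ with $|\alpha|=u$, and let
\[
 g_\alpha(y,z)=\sum_\beta f_{\alpha\cup\beta}(y,z),
\]
the sum being over all $\beta$, the empty set included. Two facts follow from
\eqref{eq:ES}. For fixed $z$, the function $g_\alpha(\cdot,z)$ is the
$\alpha$-component of $f(\cdot,z)$. For fixed $y$, the $\beta$-component of
$g_\alpha(y,\cdot)$ is $f_{\alpha\cup\beta}(y,\cdot)$.

Since $1-q/2=1/\kappa_u$, H\"older's inequality in $w$ gives, at every point,
\begin{align*}
 \sum_{w=1}^{3u}\Bigl(\sum_{|\beta|=w}f_{\alpha\cup\beta}^2\Bigr)^{q/2}
 &\le(3u)^{1/\kappa_u}
  \Bigl(\sum_{|\beta|\le3u}f_{\alpha\cup\beta}^2\Bigr)^{q/2}\\
 &\le2\cdot64\,
  \Bigl(\sum_\beta\rho^{2|\beta|}f_{\alpha\cup\beta}^2\Bigr)^{q/2}.
\end{align*}
Here we used $3u\le2^{5u-1}$, and $\rho^{-6u}\le64$ from \eqref{eq:rho}. By
Lemma~\ref{lem:low} in the variable $z$, the integral in $z$ of the last
expression is at most $128\,\E_z\abs{g_\alpha(y,z)}^q$. Integrate in $y$ and
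sum over $\alpha$.
\end{proof}

\section{Contraction on balanced bidegrees}

Call a pair of positive integers $(u,v)$ \emph{balanced} if $v\le3u$ and
$u\le3v$. Equivalently, both $u$ and $v$ are at most $\frac34(u+v)$. Let
$\mathcal B$ be the set of balanced pairs.

\begin{proposition}
\label{prop:balanced}
For every $f:\Omega\to[0,1]$ and every $A\subseteq[n]$,
\[
 \sum_{(u,v)\in\mathcal B}\frac{M^A_{u,v}}{(u+v)^{25}}
 \le\frac14\,\Gamma_nJ(f)+\frac14\Var f .
\]
\end{proposition}

\begin{proof}
We may assume that $A$ and its complement are nonempty, since otherwise the
left side is zero. Let $r=u+v$. Apply Lemma~\ref{lem:three} to
$a_{\alpha\beta}=\abs{f_{\alpha\cup\beta}}$ with $|\alpha|=u$ and
$|\beta|=v$. Lemma~\ref{lem:four} gives $\E W^2\le9^r\Var f$, and
$9^{r/\kappa_r}\le9^{1/4}<2$. A weighted geometric mean of nonnegative numbers
is at most their sum, so
\[
 M^A_{u,v}
 \le2\,X_{u,v}^{\kappa_u/\kappa_r}\,Y_{u,v}^{\kappa_v/\kappa_r}
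   (\Var f)^{1/\kappa_r}
 \le2\bigl(X_{u,v}+Y_{u,v}+\Var f\bigr).
\]
For a balanced pair, $u/r$ and $v/r$ are at most $3/4$, and
$(3/4)^{25}\le2^{-10}$. Thus
\begin{equation}
\label{eq:one-pair}
 \frac{M^A_{u,v}}{r^{25}}
 \le2^{-9}\left(\frac{X_{u,v}}{u^{25}}+\frac{Y_{u,v}}{v^{25}}\right)
 +\frac{2\Var f}{r^{25}} .
\end{equation}

Every restriction of $f$ takes values in $[0,1]$ and has at most $n$
variables. Lemma~\ref{lem:rows} and \eqref{eq:Gamma} therefore give
\[
 \sum_{(u,v)\in\mathcal B}\frac{X_{u,v}}{u^{25}}
 \le2^7\,\E_z\G\bigl(f(\cdot,z)\bigr)
 \le2^7\,\Gamma_n\,\E_zJ\bigl(f(\cdot,z)\bigr)
 =2^7\,\Gamma_n\sum_{i\in A}\norm{L_if}_1 .
\]
The sum of $Y_{u,v}/v^{25}$ satisfies the same bound with the complement of
$A$ in place of $A$. Together the two sums are at most $2^7\Gamma_nJ(f)$.

There are fewer than $r$ pairs with $u+v=r$. The last term of
\eqref{eq:one-pair} thus contributes at most
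$2\sum_{r\ge2}r^{-24}\Var f\le\frac14\Var f$. Summing \eqref{eq:one-pair}
over $\mathcal B$ finishes the proof.
\end{proof}

\section{Random splitting of the coordinates}

Now let $A$ be a uniformly random subset of $[n]$.

\begin{lemma}
\label{lem:capture}
For every $f$,
\[
 \sum_{r\ge2}\frac{M_r(f)}{r^{25}}
 \le2\,\E_A\sum_{(u,v)\in\mathcal B}\frac{M^A_{u,v}}{(u+v)^{25}} .
\]
\end{lemma}

\begin{proof}
A set $S$ of size $r\ge2$ is of the form $\alpha\cup\beta$ in exactly one way,
with $\alpha=S\cap A$. The term $r^{-25}\E\abs{f_S}^{q_r}$ appears in the sum
over $\mathcal B$ precisely when $r/4\le|S\cap A|\le3r/4$. Let $\pi_r$ be the
probability of this event. The variable $|S\cap A|$ is binomial with mean
$r/2$ and variance $r/4$. For $r\ge8$, Chebyshev's inequality gives
$\pi_r\ge1-4/r\ge1/2$. For $2\le r\le7$, the exact values listed in
Appendix~\ref{app:numerics} are also at least $1/2$.
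\end{proof}

\section{Closing the bootstrap}

\begin{proof}[Proof of Theorem~\ref{thm:moment}]
The component $f_{\{i\}}$ is an average of $L_if$, and
$\abs{f_{\{i\}}}\le1$. Hence
\[
 M_1(f)=\sum_i\E\abs{f_{\{i\}}}^{3/2}\le\sum_i\norm{L_if}_1=J(f).
\]
Combining this with Lemma~\ref{lem:capture}, Proposition~\ref{prop:balanced}
and \eqref{eq:VIJ}, we get
\[
 \G(f)\le J(f)+\frac12\Gamma_nJ(f)+\frac12\Var f
 \le\Bigl(\frac32+\frac12\Gamma_n\Bigr)J(f).
\]
This holds for every $f$ allowed in \eqref{eq:Gamma}, so
$\Gamma_n\le\frac32+\frac12\Gamma_n$. Since $\Gamma_n$ is finite,
$\Gamma_n\le3$.
\end{proof}

\section{Boosters and pointwise sparsity}
\label{sec:boosters}

Throughout this section $f$ is Boolean, $V=\Var f>0$, and $I=I(f)=KV$.
Theorem~\ref{thm:moment} then says that $\G(f)\le6I$.

\begin{lemma}[Small values carry little mass]
\label{lem:small}
For $0<\delta\le1$,
\[
 \sum_{S\ne\emptyset}
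 \E\Bigl[f_S^2\,\one\bigl\{\abs{f_S}\le(\delta|S|^{-25})^{5|S|/2}\bigr\}\Bigr]
 \le6\delta I .
\]
\end{lemma}

\begin{proof}
Let $s=|S|$. Since $\delta s^{-25}\le1$ and $\kappa_s\le5s$, on the indicated
event we have $\abs{f_S}^{2/\kappa_s}\le\delta s^{-25}$. Equivalently,
$f_S^2\le\delta s^{-25}\abs{f_S}^{q_s}$. The sum is therefore at most
$\delta\,\G(f)$.
\end{proof}

\begin{theorem}[Boosters of prescribed size]
\label{thm:size}
Let $r\ge1$ be an integer and $0<\eta\le1$. Suppose that
$\sum_{1\le|S|\le r}\norm{f_S}_2^2\ge\eta V$. Then, with probability at least
$\frac14\eta^29^{-r}V$ over $x$, there is a set $T$ with $|T|\le r$ and
\[
 b_T(x)\ge2^{-r}\left(\frac{\eta}{12Kr^{25}}\right)^{5r/2}.
\]
\end{theorem}

\begin{proof}
Put $\delta=\eta/(12K)$, $\tau=(\delta r^{-25})^{5r/2}$, and
\[
 Z(x)=\sum_{1\le|S|\le r}f_S(x)^2\,\one\{\abs{f_S(x)}>\tau\}.
\]
For $1\le|S|\le r$, the number $\tau$ is at most the threshold in
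Lemma~\ref{lem:small}. So $\E Z\ge\eta V-6\delta I=\eta V/2$. By
Lemma~\ref{lem:four}, $\E Z^2\le9^rV$. Cauchy--Schwarz gives
\[
 \Pr\{Z>0\}\ge\frac{(\E Z)^2}{\E Z^2}\ge\frac14\eta^29^{-r}V .
\]
If $Z(x)>0$, choose $S$ with $1\le|S|\le r$ and $\abs{f_S(x)}>\tau$. The signs
in \eqref{eq:ES} sum to zero, so
\[
 f_S(x)=\sum_{T\subseteq S}(-1)^{|S\setminus T|}
 \bigl(\E[f\mid x_T]-\E f\bigr).
\]
One of these $2^{|S|}$ terms has absolute value at least $2^{-r}\tau$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Take $r=\lfloor4K\rfloor$. By \eqref{eq:tail} with $k=4K$,
Theorem~\ref{thm:size} applies with $\eta=3/4$. The probability is at least
$\frac9{64}9^{-4K}V\ge\frac183^{-8K}V$. Since $4K\ge4$, we have
\[
 12Kr^{25}/\eta\le16K(4K)^{25}\le(4K)^{27},
 \qquad
 2^r\le(4K)^{2K}.
\]
The boost is therefore at least $(4K)^{-272K}$.
\end{proof}

In threshold problems one wants the booster to be a small set of present
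elements. For small bias this follows at once.

\begin{corollary}[Increasing functions]
\label{cor:monotone}
Let $f$ be increasing on $\{0,1\}^n$ with the $p$-biased measure. Put
$\tau=(4K)^{-300K}$ and suppose that $p\le\tau/(8K)$. With probability at
least $\frac183^{-8K}V$, the support of $x$ contains a set $T$ such that
$|T|\le4K$ and
\[
 \E\bigl[f\bigm|\text{all coordinates in $T$ equal }1\bigr]\ge\E f+\tau/2 .
\]
\end{corollary}

\begin{proof}
Let $T'$ be the set given at $x$ by Theorem~\ref{thm:main}, and let
$T=\{i\in T':x_i=1\}$. Dropping the condition that the coordinates in
$T'\setminus T$ vanish changes the conditional mean by at most
$4Kp\le\tau/2$. Thus $b_T(x)\ge\tau/2$. The mean moves upward because $f$ is
increasing.
\end{proof}

The next result should be compared with \cite[Theorem 10.47]{ODonnell}, where
the families have size $\exp(O(k^2))$.

\begin{theorem}[Pointwise sparsity]
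\label{thm:sparse}
Let $0<\varepsilon\le1/2$ and $k=K/\varepsilon$. For each $x$ there is a
family $\mathcal F_x$ of at most $k^{151k}$ sets, each of size at most $k$,
such that
\[
 \E_x\sum_{S\ne\emptyset,\ S\notin\mathcal F_x}f_S(x)^2\le3\varepsilon V .
\]
\end{theorem}

\begin{proof}
Note that $k\ge2$. Let $W=\sum_{1\le|S|\le k}f_S^2$. If
$W(x)>9^k/\varepsilon$, let $\mathcal F_x$ be empty. Otherwise let
\[
 \mathcal F_x=\{S:1\le|S|\le k,\ \abs{f_S(x)}>k^{-73k}\}.
\]
Then $|\mathcal F_x|\le k^{146k}9^k/\varepsilon\le k^{151k}$.

The omitted mass has three parts. Sets of size greater than $k$ contribute at
most $\varepsilon V$, by \eqref{eq:tail}. Next, Lemma~\ref{lem:four} gives
\[
 \E\bigl[W\one\{W>9^k/\varepsilon\}\bigr]
 \le\varepsilon9^{-k}\E W^2\le\varepsilon V .
\]
Finally, take $\delta=1/(6k)$ in Lemma~\ref{lem:small}. For $|S|\le k$ the
threshold there is at least $(6k^{26})^{-5k/2}\ge k^{-73k}$. So the values
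$\abs{f_S(x)}\le k^{-73k}$ contribute at most $6\delta I=\varepsilon V$.
\end{proof}

\begin{corollary}[Entropy]
\label{cor:entropy}
On every product probability space, with $\log_+=\max(\log,0)$,
\[
 \sum_{S\ne\emptyset}\E\Bigl[f_S^2\log_+\frac1{f_S^2}\Bigr]
 \le15\,I+130\sum_{S\ne\emptyset}|S|\log|S|\,\norm{f_S}_2^2 .
\]
\end{corollary}

\begin{proof}
For $t>0$ and $\lambda\ge1$ we have $\log_+t\le t/\lambda+\log\lambda$. With
$s=|S|$, take $t=\abs{f_S}^{-2/\kappa_s}$ and $\lambda=\kappa_ss^{25}$, and
multiply by $\kappa_sf_S^2$. This gives
\[
 f_S^2\log_+\frac1{f_S^2}
 \le s^{-25}\abs{f_S}^{q_s}+5s(\log5+26\log s)\,f_S^2 .
\]
Integrate, sum over $S$, and use $\G(f)\le6I$ and $6+5\log5<15$.
\end{proof}

\section{Relation to \texorpdfstring{\cite{KKLMS}}{the uniform cube} and limits of the result}
\label{sec:limits}

On the uniform cube $\abs{f_S(x)}=|\widehat f(S)|$ for all $x$. There,
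Theorem~\ref{thm:sparse} and Corollary~\ref{cor:entropy} reduce to the
concentration and entropy theorems of \cite{KKLMS}. On a general space no
fixed small family of sets can carry the spectrum, as the disjunction of $n$
bits of bias $1/n$ shows. The family has to depend on $x$, and we estimate
$f_S(x)$ pointwise for that reason.

Bourgain's proof applies hypercontractivity once, to a symmetrization of $f$
of degree about $K$. It isolates $\exp(O(K))$ coordinates at each point, and
these have $\exp(O(K^2))$ subsets of size $O(K)$. Our proof never isolates
coordinates. It bounds the components directly, and the loss at level $r$ is
$(Kr)^{O(r)}$.

The remarks below show how far the bounds are from optimal. In each example
$F$ is a balanced function with values $\pm1$ and $f=(1+F)/2$, so that
$K=I(F)$ and $b_T(x)=\frac12\abs{\E[F\mid x_T]}$. For a product of balanced
$\pm1$-valued functions of disjoint blocks, total influences add and
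conditional means multiply.

\begin{remark}[The boost is exponentially small]
Fix $C>0$ and an odd $L>16C^2$. On the uniform cube, let $F$ be the product of
$m$ copies of $\Maj_L$ on disjoint blocks. Then $m\le K\le m\sqrt L$. If
$|T|\le CK$, at least $m/2$ blocks contain at most $2C\sqrt L<L/2$
coordinates of $T$. The majority of such a block is not determined by $x_T$,
so its conditional mean has absolute value at most $1-2^{1-L}$. Hence, for
every $x$,
\[
 b_T(x)\le(1-2^{1-L})^{m/2}\le\exp\bigl(-2^{-L}L^{-1/2}K\bigr).
\]
\end{remark}

\begin{remark}[The probability is exponentially small]
Take $m$ blocks of $N$ bits with bias $p$, where $(1-p)^N=1/2$. Let $F_j=1$ if
the $j$th block is identically zero and $F_j=-1$ otherwise, and let
$F=\prod_jF_j$. Then $I(F_j)=2Np\in[1,2]$, so $m\le K\le2m$. With probability
$1-2^{-m}$ some block of $x$ is identically zero. For such $x$ and every $T$,
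\[
 b_T(x)\le(1-p)^{-|T|}-1 .
\]
For bounded $|T|$ this tends to $0$ as $N\to\infty$. So no theorem whose size
and boost depend only on $K$ can guarantee a probability above $2^{-K/2}$.
\end{remark}

\begin{remark}[Boosters of fixed size]
Let $F$ be the product of $r$ copies of $\Maj_L$ on disjoint blocks. The
weight of $\Maj_L$ on level one is at least $2/\pi$, so
Theorem~\ref{thm:size} applies with $\eta=(2/\pi)^r$. A set of at most $r$
coordinates has a nonzero boost only if it meets each block once, and then the
boost is at most $L^{-r/2}\le(r/K)^r$. As $L\to\infty$ we have $K\to\infty$.
Thus for fixed $r$ and $\eta\le(2/\pi)^r$, the best boost that can be
guaranteed is $K^{-\Theta(r)}$.
\end{remark}

\begin{remark}[The remaining logarithm]
On the uniform cube,
$b_T(x)\le\sum_{\emptyset\ne S\subseteq T}|\widehat f(S)|$. A booster of size
$O(K)$ and strength $\exp(-O(K))$ would therefore give a nonconstant Fourier
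coefficient of size $\exp(-O(K))$. For balanced $f$ this is the Fourier
min-entropy--influence conjecture, which we do not prove. Any improvement in
the order of the exponent $K\log K$ in Theorem~\ref{thm:main} would improve
the min-entropy bound of \cite{KKLMS} for such functions.
\end{remark}

\appendix

\section{Numerical values}
\label{app:numerics}

The probabilities needed in Lemma~\ref{lem:capture} are
\[
\begin{array}{c|cccccc}
r&2&3&4&5&6&7\\
\hline
\text{allowed }|S\cap A|&1&1,2&1,2,3&2,3&2,3,4&2,3,4,5\\
\pi_r&1/2&3/4&7/8&5/8&25/32&7/8
\end{array}
\]
The coefficient of $\Gamma_n$ in the bootstrap is the product of four numbers:
$2$ from the random splitting, $2$ from the fourth moment, $128$ from the row
estimate, and $(3/4)^{25}$ from the weight. Since
$(3/4)^5=243/1024<1/4$, this product is less than $1/2$. We have not tried to
optimize the constants.

\end{document}
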